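# Odd-Dimensional Hyperbolic Manifolds Do Not Fibre over Surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** A closed hyperbolic manifold can fibre over the circle, and it is an open problem whether it can fibre over anything else. We prove that, whenever a closed real hyperbolic manifold of odd dimension is a fibre bundle, the base has zero Euler characteristic and is not a torus of dimension $>1$. In particular, such a manifold never fibres over a surface. Nothing is assumed about the fibre. In even dimensions, we show that a bundle over a surface can be hyperbolic only if its monodromy on the spinor-twisted cohomology of the fibre has maximal Toledo invariant.

## 1. Introduction

**1.1.** Fibre bundles over surfaces are a basic source of hyperbolic manifolds. Gromov, Lawson, and Thurston found real hyperbolic structures on nontrivial disc bundles [GLT]. Anan′in and Grossi designed a version of Poincaré's Polyhedron Theorem for building bundles over surfaces [AGr], and it produces many complex hyperbolic examples [AGG]. All these manifolds are noncompact. It is natural to ask whether the two classes singled out in [AGr], compact manifolds and bundles over surfaces, can meet: does a closed hyperbolic manifold ever fibre over a surface? More generally, which manifolds can occur as the base?

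The circle does occur. This was discovered by Jørgensen in dimension $3$ [Jør], and there are now cusped examples in dimension $5$ [IMM]. To our knowledge, no other base has ever been realized.

**1.2.** The known obstructions are of limited scope. Fibres of dimension $1$ or $3$ are impossible because they force a subgroup $\mathbb Z^2$ (in dimension $3$, by geometrization and Mostow rigidity). For fibres of higher dimension, there is no classification to appeal to. Kapovich proved that a closed complex hyperbolic surface is not a surface bundle [Kap], but his proof depends on complex geometry. The corresponding question for real hyperbolic $4$-manifolds is open [Rei, §4], although atoroidal surface bundles over surfaces exist [KLe]. In odd dimensions, the Euler characteristic gives no information, and its usual substitute is the $L^2$-torsion. For a bundle $F\to M\to B$ with $L^2$-acyclic fibre, Lück's formula reads $\rho^{(2)}(M)=\chi(B)\rho^{(2)}(F)$ [Lüc, Corollary 3.103]. This leads to no contradiction when $\chi(B)\ne0$.

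**1.3.** We show that *a closed hyperbolic manifold of odd dimension fibres neither over a base with $\chi(B)\ne0$ nor over a torus of dimension $>1$* (Theorem 3.4 and Corollary 3.5). This rules out all surfaces, all negatively curved $4$-manifolds, and all even-dimensional negatively curved locally symmetric spaces. For surfaces, the result appears to be new in every odd dimension $\ge7$. The obstruction depends only on the fundamental group.

The proof compares the Reidemeister torsion of $M$ with the $L^2$-torsion of the covering of $M$ whose group is $\pi_1B$. Both are taken with coefficients in a large representation $V$ of the isometry group for which $M$ is acyclic. If $\chi(B)\ne0$, the fibre has to be $V$-acyclic as well, and then the two torsions are equal. On the other hand, their difference is a sum over the closed geodesics of $M$ that cannot be homotoped into the fibre. For suitable $V$, the shortest of these geodesics dominate and the sum does not vanish.

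The formula for the difference (Proposition 2.5) is assembled from known results. The expression of torsion through closed geodesics is due to Fried [Fri], and its separation into conjugacy classes is due to Lott [Lot]. Large acyclic coefficients were studied by Bergeron and Venkatesh [BVe] and by Müller and Pfaff [MPf]. What is new is their use against fibrations.

We do not settle the even-dimensional case, and surface bundles over surfaces in particular remain open. There we obtain a necessary condition: the monodromy must give a maximal representation of the surface group (Theorem 4.2).

## 2. Preliminaries

General references for this section are [Lüc] and [MPf]. *Hyperbolic* means of constant curvature $-1$. A group is *of type F* if it has a finite classifying complex.

**2.1. Torsion.** Let $Q$ be a countable group. Denote by $\mathcal NQ$ its von Neumann algebra, by $\operatorname{tr}_Q$ the trace, and by $\dim_Q$ the dimension. The latter is defined for all $\mathcal NQ$-modules and is additive [Lüc, Theorem 6.7].

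Let $C$ be a finite cochain complex of finitely generated free $\mathcal NQ$-modules with chosen bases. It is exact if and only if its Laplacians $\Delta_p$ are invertible. In this case, its *torsion* is
$$t(C):=\frac12\sum_p(-1)^{p+1}p\,\operatorname{tr}_Q\log\Delta_p.$$
The torsion is additive on based short exact sequences of exact complexes [Lüc, Theorem 3.35].

Suppose that $Q$ is a quotient of a group $\Gamma$ and that $V$ is a finite-dimensional complex representation of $\Gamma$ with determinant $1$. Then $\Gamma$ acts diagonally on $V\otimes\mathcal NQ$. Given a finite connected CW-complex $X$ and a homomorphism $\pi_1X\to\Gamma$, the cells of $X$ provide bases for $C^*(X;V\otimes\mathcal NQ)$. When this complex is exact, we denote its torsion by $t_Q(X;V)$. It is a simple homotopy invariant. For $Q=1$, we get the logarithm $t_1(X;V)$ of the absolute value of the Reidemeister torsion. We need two observations.

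- If $\pi_1X\to Q$ is trivial, then $C^*(X;V\otimes\mathcal NQ)=C^*(X;V)\otimes\mathcal NQ$. So, if in addition $H^*(X;V)=0$, then
$$t_Q(X;V)=t_1(X;V).\tag{1}$$
- If $\Gamma$ is the fundamental group of a closed hyperbolic manifold $M$, then its Whitehead group vanishes [FJo]. Hence, $t_Q(M;V)$ can be computed from any finite $K(\Gamma,1)$.

**2.2. Coefficients.** For the rest of this section, $n=2m+1\ge3$, $G:=\mathrm{SO}_0(n,1)$, $K:=\mathrm{SO}(n)$, and $M=\Gamma\backslash G/K$ is a closed oriented hyperbolic manifold. Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition. Weights are written in the standard coordinates, and Casimir operators are normalized as in [MPf, §2].

For an integer $k\ge3m$, let $V_k$ be the irreducible complex representation of $G$ with highest weight
$$(2k-1,\dots,2k-1,k)\in\mathbb Z^{m+1}.$$
The associated flat bundle carries its canonical (admissible) Hermitian metric [MMu].

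**2.3. Lemma.** *On every covering of $M$, the Laplacians on $V_k$-valued $L^2$-forms satisfy $\Delta_p\ge1$ for all $p$.*

**Proof.** By Kuga's formula, $\Delta_p=\nabla^*\nabla+c-\Omega_K$, where $c$ is the Casimir eigenvalue of $V_k$ and $\Omega_K$ is the Casimir operator of $K$ acting on the fibre $\Lambda^p\mathfrak p^*\otimes V_k$ [MPf, §§3–4]. Put $a:=2k-1$. Then
$$c=k^2+\sum_{i=1}^m\big((a+i)^2-i^2\big)=k^2+ma^2+m(m+1)a.$$
The coordinates of every weight of $K$ in the fibre have absolute value at most $a+1$. Therefore,
$$\Omega_K\le\sum_{i=1}^m\Big(\big(a+i+\tfrac12\big)^2-\big(i-\tfrac12\big)^2\Big)=m(a+1)^2+m^2(a+1).$$
It follows that $c-\Omega_K\ge k^2-2mk-m^2\ge1$. ∎

**2.4. The Cheeger–Müller theorem.** Let $N$ be a normal subgroup of $\Gamma$ and let $Q:=\Gamma/N$. The $L^2$-de Rham complex of the covering $N\backslash G/K$ is homotopy equivalent to the cellular one [Shu]. So, Lemma 2.3 implies that
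$$H^*(\Gamma;V_k\otimes\mathcal NQ)=0,\tag{2}$$
and $t_Q(M;V_k)$ is defined. Using the Laplacians on forms on this covering, put
$$\theta_Q(s):=\sum_p(-1)^pp\,\operatorname{tr}_Qe^{-s\Delta_p}.$$
The *analytic torsion* is the zeta-regularized value of $\frac12\int_0^\infty\theta_Q(s)\,\frac{ds}s$. On a closed odd-dimensional manifold with unimodular coefficients, analytic and combinatorial torsions coincide. This is proved in [Mül] for $Q=1$ and in [BFK], [BCFM], and [Zha] for arbitrary $Q$. Thus, the analytic torsion equals $t_Q(M;V_k)$.

To compute it, we introduce some notation. An element $1\ne\gamma\in\Gamma$ has a translation length $\ell_\gamma>0$ and a rotational part $r_\gamma\in\mathrm{SO}(2m)$, and it is the $n_\gamma$-th power of a primitive element. Put
$$D_\gamma:=e^{m\ell_\gamma}\det(1-e^{-\ell_\gamma}r_\gamma)>0.$$
Adding $(m,\dots,1,0)$ to the highest weight of $V_k$, we get a sequence $(\lambda_0,\dots,\lambda_m)$. Delete $\lambda_j$ from this sequence and subtract $(m-1,\dots,1,0)$. The result is the highest weight of an irreducible representation $\sigma_j^+$ of $\mathrm{SO}(2m)$. Changing the sign of its last coordinate gives another one, $\sigma_j^-$. Let $\chi_j$ be the character of $\sigma_j^+\oplus\sigma_j^-$. This sum is self-dual, so $\chi_j$ is real. Note that
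$$\lambda_m=k,\qquad\lambda_j\ge2k\ \text{ for }j<m,\qquad\sigma_m^\pm\ \text{has highest weight }(2k,\dots,2k,\pm2k).\tag{3}$$

**2.5. Proposition.** *For every normal subgroup $N\subset\Gamma$ with quotient $Q$,*
$$t_1(M;V_k)-t_Q(M;V_k)=\frac12\sum_{[\gamma],\ \gamma\notin N}\frac1{n_\gamma D_\gamma}\sum_{j=0}^m(-1)^{j+1}\chi_j(r_\gamma)\,e^{-\lambda_j\ell_\gamma}.$$
*The sum is over conjugacy classes of $\Gamma$ and converges absolutely.*

**Proof.** On $G/K$, the operator $e^{-s\Delta_p}$ is the convolution with a function $H_s^p:G\to\operatorname{End}(\Lambda^p\mathfrak p^*\otimes V_k)$. Put $h_s:=\sum_p(-1)^pp\operatorname{tr}H_s^p$. This $K$-finite function belongs to all Harish-Chandra Schwartz spaces [MPf, §3]. The heat kernel of a quotient is obtained by summing over its fundamental group. Hence,
$$\theta_Q(s)=\int_{\Gamma\backslash G}\sum_{\gamma\in N}h_s(g^{-1}\gamma g)\,dg,\qquad\theta_1(s)-\theta_Q(s)=\sum_{[\gamma],\ \gamma\notin N}\int_{\Gamma_\gamma\backslash G}h_s(g^{-1}\gamma g)\,dg,$$
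where $\Gamma_\gamma$ is the centralizer of $\gamma$. The last integrals are the hyperbolic terms of the Selberg trace formula (see [Wal] and [Fri]):
$$\int_{\Gamma_\gamma\backslash G}h_s(g^{-1}\gamma g)\,dg=\frac{\ell_\gamma}{n_\gamma D_\gamma}\sum_\sigma\overline{\operatorname{tr}\sigma(r_\gamma)}\cdot\frac1{2\pi}\int_{\mathbb R}\operatorname{tr}\pi_{\sigma,\nu}(h_s)\,e^{-i\nu\ell_\gamma}\,d\nu.$$
Here $\sigma$ runs over the irreducible representations of $\mathrm{SO}(2m)$, and $\pi_{\sigma,\nu}$ is the unitary principal series.

Let $c_{\sigma,\nu}$ be the Casimir eigenvalue of $\pi_{\sigma,\nu}$. By Kuga's formula and Frobenius reciprocity,
$$\operatorname{tr}\pi_{\sigma,\nu}(h_s)=e^{-s(c-c_{\sigma,\nu})}\sum_p(-1)^pp\,\dim\big(\sigma\otimes\Lambda^p\mathfrak p^*\otimes V_k\big)^{\mathrm{SO}(2m)}.$$
As a representation of $\mathrm{SO}(2m)$, we have $\mathfrak p^*=\mathbb R\oplus\mathbb R^{2m}$. So, in the representation ring,
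$$\sum_p(-1)^pp\,\Lambda^p\mathfrak p^*\otimes V_k=\sum_q(-1)^{q+1}\Lambda^q\mathbb R^{2m}\otimes V_k=\sum_{j=0}^m(-1)^{j+1}(\sigma_j^++\sigma_j^-).$$
The second equality follows from Kostant's theorem, and $c-c_{\sigma_j^\pm,\nu}=\nu^2+\lambda_j^2$ (see [MPf, §2] for both facts). Thus, $\operatorname{tr}\pi_{\sigma,\nu}(h_s)$ equals $(-1)^{j+1}e^{-s(\nu^2+\lambda_j^2)}$ for $\sigma=\sigma_j^\pm$ and vanishes for all other $\sigma$. Consequently,
$$\theta_1(s)-\theta_Q(s)=\sum_{[\gamma],\ \gamma\notin N}\frac{\ell_\gamma}{n_\gamma D_\gamma}\sum_{j=0}^m(-1)^{j+1}\chi_j(r_\gamma)\,\frac{e^{-s\lambda_j^2-\ell_\gamma^2/4s}}{\sqrt{4\pi s}}.$$

This function is exponentially small as $s\to0$ and, by Lemma 2.3, as $s\to\infty$. So, its integral against $ds/s$ needs no regularization. It remains to use 2.4 and
$$\int_0^\infty\frac{e^{-s\lambda^2-\ell^2/4s}}{\sqrt{4\pi s}}\,\frac{ds}s=\frac{e^{-\lambda\ell}}\ell.$$
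There are $O(e^{2mx})$ conjugacy classes with $\ell_\gamma\le x$, the numbers $D_\gamma$ are bounded away from $0$, and $\lambda_j\ge3m$. This gives the absolute convergence and justifies termwise integration. ∎

## 3. Bundles of Odd Dimension

By a *bundle* $F\to E\to B$ we mean a locally trivial bundle of closed manifolds with $E$ connected and $\dim B>0$. Replacing $B$ by a finite covering, we can and do assume $F$ to be connected. The following well-known fact reduces our problem to one about groups.

**3.1. Lemma.** *If $E$ is aspherical, then so are $F$ and $B$. Hence, $1\to\pi_1F\to\pi_1E\to\pi_1B\to1$ is an exact sequence of groups of type F, and $\pi_1B\ne1$.*

**Proof.** The universal coverings form a bundle $\widetilde E\to\widetilde B$ with connected finite-dimensional fibre $\widehat F$. Fix a field of coefficients. Let $p$ and $q$ be the top degrees in which $\widetilde B$ and $\widehat F$ have nonzero homology. The nonzero term $E^2_{pq}$ of the Serre spectral sequence survives. Since $\widetilde E$ is contractible, $p=q=0$. So, $\widetilde B$ is simply connected and acyclic over every field, hence contractible. The homotopy sequence of the bundle gives the rest. ∎

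Consider an extension $1\to N\to\Gamma\to Q\to1$ of groups of type F and a finite-dimensional complex representation $V$ of $\Gamma$. The spaces $W^q:=H^q(N;V)$ are finite-dimensional representations of $Q$. Let $L$ be a sofic quotient of $Q$ through which all of them factor. Such an $L$ always exists: the image of $Q$ in $\mathrm{GL}\big(\bigoplus_qW^q\big)$ is finitely generated and linear, hence residually finite. Put
$$b_p:=\dim_LH^p(Q;\mathcal NL),\qquad I:=\{p\mid b_p\ne0\},\qquad J:=\{q\mid W^q\ne0\}.$$
Since $\sum_p(-1)^pb_p=\chi(Q)$, the set $I$ is nonempty if $\chi(Q)\ne0$.

**3.2. Lemma.** *If $I$ and $J$ are nonempty, then $\dim_LH^i(\Gamma;V\otimes\mathcal NL)>0$ for $i=\min I+\min J$ and for $i=\max I+\max J$.*

**Proof.** As $N$ is of type F and acts trivially on $\mathcal NL$, the Hochschild–Serre spectral sequence has the form
$$E_2^{pq}=H^p(Q;W^q\otimes\mathcal NL)\Longrightarrow H^{p+q}(\Gamma;V\otimes\mathcal NL).$$
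We use the theorem of Boschheidgen and Jaikin-Zapirain [BJa]: if $L$ is sofic and $\rho:L\to\mathrm{GL}_r(\mathbb C)$ is a representation, then the substitution $g\mapsto\rho(g)\otimes g$ multiplies the von Neumann rank of every matrix over $\mathbb CL$ by $r$. Applied to the coboundary matrices of a finite $K(Q,1)$, it gives
$$\dim_LE_2^{pq}=b_p\dim W^q.$$
Take $p=\min I$ and $q=\min J$. The differentials leaving the position $(p,q)$ land in zero modules, and those arriving there come from modules of dimension $0$. Hence, $\dim_LE_\infty^{pq}=b_p\dim W^q>0$. For the maxima, the roles of the two kinds of differentials are interchanged. ∎

Next, we show that the torsion detects every nontrivial quotient.

**3.3. Proposition.** *Let $M$ and $\Gamma$ be as in 2.2 and let $Q=\Gamma/N\ne1$. Then $t_Q(M;V_k)\ne t_1(M;V_k)$ for infinitely many $k$.*

**Proof.** Let $\ell$ be the least translation length of an element of $\Gamma\setminus N$. The length spectrum is discrete, so we can choose $\ell'\in(\ell,2\ell]$ such that no closed geodesic has length in $(\ell,\ell')$. For every $k\ge0$, let $\psi_k^\pm$ be the irreducible character of $\mathrm{SO}(2m)$ with highest weight $k\mu^\pm$, where $\mu^\pm:=(2,\dots,2,\pm2)$. Define the finite nonempty sum
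$$a_k:=\sum_{[\gamma],\ \gamma\notin N,\ \ell_\gamma=\ell}\frac{\psi_k^+(r_\gamma)+\psi_k^-(r_\gamma)}{n_\gamma D_\gamma}.$$

By (3), the terms of Proposition 2.5 with $j=m$ and $\ell_\gamma=\ell$ add up to $\frac12(-1)^{m+1}a_ke^{-k\ell}$. In every other term, either $\lambda_j\ge2k$ or $\ell_\gamma\ge\ell'$. In both cases,
$$e^{-\lambda_j\ell_\gamma}\le e^{-(k-3m)\ell'}e^{-3m\ell_\gamma}.$$
The series $\sum e^{-3m\ell_\gamma}/D_\gamma$ converges, and $|\chi_j|$ is bounded by a polynomial in $k$ by Weyl's dimension formula. Since $\ell'>\ell$, we obtain
$$t_1(M;V_k)-t_Q(M;V_k)=\tfrac12(-1)^{m+1}e^{-k\ell}\big(a_k+o(1)\big),\qquad k\to\infty.$$
It suffices to show that $a_k$ does not tend to $0$.

Let $r$ be a regular element of the maximal torus of $\mathrm{SO}(2m)$. By Weyl's character formula, the sequence $\big(\psi_k^\pm(r)\big)_{k\ge0}$ is a linear combination of geometric progressions with ratios $e^{w\mu^\pm}(r)$, where $w$ runs over the Weyl group. So, it satisfies the linear recurrence with characteristic polynomial $\prod_w\big(x-e^{w\mu^\pm}(r)\big)$. By continuity, the same holds for every $r$ in the torus.

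It follows that $(a_k)_{k\ge0}$ satisfies a linear recurrence all of whose characteristic roots have absolute value $1$. A matrix with such eigenvalues contracts no nonzero vector to $0$. Therefore, the only solution of this recurrence that tends to $0$ is the zero sequence. But $a_0>0$ because $\psi_0^\pm=1$. ∎

**3.4. Theorem.** *Let $\Gamma$ be the fundamental group of a closed hyperbolic manifold $M$ of odd dimension $\ge3$. Let $1\to N\to\Gamma\to Q\to1$ be an exact sequence, where $N$ and $Q$ are of type F and $Q\ne1$. Then*

**(a)** $\chi(Q)=0$;

**(b)** *if $Q$ is sofic (for instance, residually finite), all its $L^2$-Betti numbers vanish;*

**(c)** *$Q$ has no subgroup of finite index isomorphic to $\mathbb Z^d$ with $d\ge2$.*

**Proof.** The group $Q$ is torsion-free, hence infinite. Both the hypotheses and the failure of any conclusion persist when $\Gamma$ is replaced by a subgroup of finite index. So, we assume $M$ to be oriented. We will show that, if a conclusion fails, then
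$$t_Q(M;V_k)=t_1(M;V_k)\quad\text{for all }k\ge3m,\tag{4}$$
which contradicts Proposition 3.3. Fix $k\ge3m$ and write $V:=V_k$.

**First step.** Suppose that (a) or (b) fails. We claim that $H^*(N;V)=0$.

If (a) fails, take any $L$ as in Lemma 3.2. If (b) fails, take $L=Q$. In both cases, $I\ne\varnothing$. Since $L$ is a quotient of $\Gamma$, we have $H^*(\Gamma;V\otimes\mathcal NL)=0$ by (2). Lemma 3.2 forces $J=\varnothing$, as claimed.

**Second step.** We deduce (4) from $H^*(N;V)=0$.

Let $F$ and $B$ be finite classifying complexes of $N$ and $Q$. By [Geo, Theorem 7.1.10], there is a finite $K(\Gamma,1)$-complex $X$ stacked over $B$ with fibre $F$. This means that $X$ has a filtration $\varnothing=X_{-1}\subset X_0\subset X_1\subset\cdots$ in which $X_p$ is obtained from $X_{p-1}$ by attaching one copy of $F\times D^p$ along $F\times\partial D^p$ for each $p$-cell $e$ of $B$. The corresponding copy $F_e$ of $F$ has its fundamental group mapped isomorphically onto $N$.

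For any $\Gamma$-module $A$, there is an isomorphism respecting the cellular bases
$$C^*(X_p,X_{p-1};A)=\bigoplus_{\dim e=p}C^{*-p}(F_e;A).$$
We know that $H^*(F_e;V)=H^*(N;V)=0$ and that $\pi_1F_e\to Q$ is trivial. So, these complexes are exact for $A=V$ and for $A=V\otimes\mathcal NQ$. By additivity of the torsion and by (1),
$$t_Q(X;V)=\sum_e(-1)^{\dim e}\,t_Q(F_e;V)=\sum_e(-1)^{\dim e}\,t_1(F_e;V)=t_1(X;V).$$
By 2.1, we can replace $X$ by $M$. This gives (4) and proves (a) and (b).

**Third step.** Suppose that (c) fails. We can assume that $Q=\mathbb Z^d$ with $d\ge2$.

Let $R:=\mathbb CQ$ be the ring of regular functions on $(\mathbb C^\times)^d$, and consider the finite complex $C:=C^*(M;V\otimes R)$ of based free $R$-modules. Each $Q$-module $H^q(N;V)\otimes R$ is free of finite rank, so its cohomology is finite-dimensional over $\mathbb C$. By the Hochschild–Serre spectral sequence, $H^*(C)$ is finite-dimensional too. Hence, it is supported on a finite set $Z\subset(\mathbb C^\times)^d$. Let $C_z$ denote the specialization of $C$ at $z$. The complex $C_1=C^*(M;V)$ is exact by (2), so $1\notin Z$.

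Over the field of fractions of $R$, the complex $C$ is exact, and its Reidemeister torsion is a nonzero rational function $f$. At a point $z\notin Z$, the localization of $C$ is contractible. Therefore, $f$ is regular and nonzero at $z$, and $t(C_z)=\log|f(z)|$. The zeros and poles of $f$ form a hypersurface unless there are none, whereas $Z$ is finite and $d\ge2$. So, $f$ is a unit of $R$, that is, a constant multiple of a monomial. In particular, $|f|$ is constant on the compact torus $\mathbb T^d$.

The Fourier transform identifies $\mathcal NQ$ with $L^\infty(\mathbb T^d)$ and $\operatorname{tr}_Q$ with the integral against the Haar probability measure. We conclude that
$$t_Q(M;V)=\int_{\mathbb T^d}t(C_z)\,dz=\log|f(1)|=t_1(M;V).$$
This is (4) again. ∎

**3.5. Corollary.** *Suppose that a closed hyperbolic manifold $M$ of odd dimension $\ge3$ is homotopy equivalent to the total space of a bundle over $B$. Then $\chi(B)=0$, and $B$ is not covered by a torus of dimension $\ge2$. In particular, $B$ is not a surface, and every smooth map from $M$ to a surface has a critical point.*

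**Proof.** The first two claims follow from Lemma 3.1 and Theorem 3.4. A closed surface with zero Euler characteristic is covered by the torus. A submersion of a closed manifold is a bundle over its image by Ehresmann's theorem. ∎

We also obtain a restriction on the fibre, valid in all dimensions.

**3.6. Corollary.** *If a closed hyperbolic manifold is the total space of a smooth bundle $F\to M\to B$, then $F$ has a nonzero $L^2$-Betti number.*

**Proof.** If $\dim M$ is even, then $\chi(F)\chi(B)=\chi(M)\ne0$, and the claim follows. Let $\dim M$ be odd and suppose that $F$ is $L^2$-acyclic. Being residually finite, $\pi_1F$ satisfies the determinant conjecture [Lüc, Chapter 13]. So, the formula in 1.2 applies, and Corollary 3.5 gives $\rho^{(2)}(M)=\chi(B)\rho^{(2)}(F)=0$. But the $L^2$-torsion of a closed hyperbolic manifold of odd dimension is nonzero [HSc]. ∎

## 4. Bundles of Even Dimension

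In this section, $M$ is a closed hyperbolic manifold of dimension $n=2m\ge4$ whose fundamental group $\Gamma$ is lifted to $\mathrm{Spin}(n,1)$. By Selberg's lemma, every closed hyperbolic $n$-manifold has a finite covering of this kind.

**4.1.** Let $S$ be the spin representation of $\mathrm{Spin}(n,1)$, of dimension $2^m$. Over $\mathrm{Spin}(n)$, it splits into the half-spin representations $S^+\oplus S^-$. The elements of an orthonormal basis of $\mathfrak p$ act as $\frac12c_i$, where the $c_i$ are self-adjoint, interchange $S^+$ and $S^-$, and satisfy $c_ic_j+c_jc_i=2\delta_{ij}$. Hence, changing the sign of the metric on $S^-$ produces an invariant indefinite Hermitian form on $S$.

Put $T:=\frac12\sum_ie^i\wedge c_i$, where $e^i$ is the dual basis. The formula of Matsushima and Murakami [MMu] gives $\Delta_p\ge T^*T+TT^*$ on $S$-valued $p$-forms. The Clifford relations give $T^*T-TT^*=\frac14(n-2p)$. So, $\Delta_p\ge\frac14|n-2p|$ on every covering of $M$. Therefore, for every quotient $L$ of $\Gamma$,
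$$\dim_LH^p(\Gamma;S\otimes\mathcal NL)=0\quad\text{for }p\ne m.\tag{5}$$

Let $W$ be a flat Hermitian bundle of signature $(u,v)$ over a closed oriented surface $B$ with $\chi(B)<0$. Split it into a positive and a negative subbundle, $W=W^+\oplus W^-$. The Milnor–Wood inequality states that
$$|\deg W^+|\le\tfrac12\min(u,v)\,|\chi(B)|.\tag{6}$$
The monodromy of $W$ is *maximal* if $u,v>0$ and equality holds. Maximal representations are discrete and faithful [BIW].

**4.2. Theorem.** *Let $F\to M\to B$ be a smooth bundle with $\dim F>0$. Then $\dim F=2r$ is even, $(-1)^{m-r}\chi(B)>0$, and $H^q(F;S)=0$ for $q\ne r$. If $B$ is an oriented surface, then the intersection form on $W:=H^r(F;S)$ has signature $(u,u)$ with $u=2^{m-1}|\chi(F)|$, and the monodromy $\pi_1B\to\mathrm U(u,u)$ is maximal. In particular, it is discrete and faithful.*

**Proof.** Apply Lemmas 3.1 and 3.2 with $V=S$. Since $\chi(F)\chi(B)=\chi(M)\ne0$, both $I$ and $J$ are nonempty. By (5),
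$$\min I+\min J=m=\max I+\max J.$$
So, $J=\{r\}$ and $I=\{m-r\}$ for some $r$. Poincaré duality on $F$ gives $\dim F=2r$. We obtain $(-1)^{m-r}\chi(B)=b_{m-r}>0$ and $\dim W=2^m|\chi(F)|$.

Let $B$ be an oriented surface. We regard all intersection forms as Hermitian, multiplying them by $\sqrt{-1}$ when necessary. The Serre spectral sequence with coefficients in $S$ has a single nonzero row. Being multiplicative, it identifies $H^m(M;S)$ with $H^1(B;W)$ and preserves the intersection forms up to sign.

Let $E=E^+\oplus E^-$ be a flat Hermitian bundle over a closed oriented $2l$-manifold $X$. The twisted signature theorem [Ati], [Lus] states that the signature of $H^l(X;E)$ equals, up to sign,
$$2^l\int_X\operatorname{ch}(E^+-E^-)\prod_i\frac{x_i/2}{\tanh(x_i/2)},$$
where the $x_i$ are the formal roots of the tangent bundle. For $X=M$ and $E=S$, the class $\operatorname{ch}(S^+-S^-)=\pm\prod_i(e^{x_i/2}-e^{-x_i/2})$ is the Euler class up to sign, so the signature is $\pm2^m\chi(M)$. For $X=B$ and $E=W$, the signature is $\pm4\deg W^+$ because $\deg W=0$. Hence,
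$$|\deg W^+|=\tfrac14\,2^m|\chi(F)|\,|\chi(B)|=\tfrac14(u+v)\,|\chi(B)|.$$
Comparing this with (6), we see that $u=v$ and that equality holds in (6). ∎

## 5. Final Remarks

**5.1.** The circle escapes Theorem 3.4 because, for $d=1$, a finite set can carry the zeros and poles of the function $f$ of the third step. This function is the twisted Alexander invariant of $M$. Proposition 3.3 shows that, for every epimorphism $\Gamma\to\mathbb Z$, fibred or not, $f$ differs from a constant multiple of a monomial for infinitely many $k$.

**5.2.** In odd dimensions, the remaining bases have dimension $\ge3$ and zero Euler characteristic. By Corollary 3.6, an even-dimensional base would make the fibre a counterexample to the Singer conjecture, which predicts that closed aspherical manifolds of odd dimension are $L^2$-acyclic [Lüc, Chapter 11]. Our method gives no contradiction for a general base of odd dimension. The first open case is that of a surface bundle over a $3$-manifold.

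**5.3.** In even dimensions, $\chi(F)\ne0$, so no nonzero finite-dimensional coefficients make the fibre acyclic, and the second step of the proof of Theorem 3.4 is unavailable. Theorem 4.2 replaces acyclicity by equality in the Milnor–Wood inequality. To exclude hyperbolic surface bundles over surfaces, it would suffice to show that this inequality is always strict for $H^1(F;S)$. We do not know whether it is.
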